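# Hénon maps that are not pruned horseshoes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the braid type conjecture of de Carvalho and Hall, and the topological form of Cvitanović's pruning front conjecture. For an open set of parameters, containing dissipative maps of both orientations, the Hénon map has infinitely many periodic orbits whose braid types do not occur in Smale's horseshoe. Such a map is not a limit of prunings of the horseshoe, even after all continua of zero entropy are collapsed. An explicit example is $(x,y)\mapsto(\frac23-x^2-y,\,x)$. A second obstruction shows that, at every Jacobian, the pruning front conjecture fails for arbitrarily $C^\infty$-small perturbations of the Hénon family.

## 1. Introduction

Let $H_{a,b}(x,y)=(a-x^2-by,\,x)$ with $b\neq0$. Let $F_+$ be Smale's horseshoe. It maps a stadium into itself, and its periodic points lie in a hyperbolic Cantor set, apart from one sink. Let $F_-=F_+\circ R$ be the orientation-reversing horseshoe, where $R$ is reflection in the long axis of the stadium.

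Suppose $Y,Y'$ are finite invariant sets of plane homeomorphisms $f,f'$. They have the same *braid type*, written $(f,Y)\cong(f',Y')$, if there is a homeomorphism $h$ with $hY=Y'$ such that $hfh^{-1}$ is isotopic to $f'$ rel $Y'$. We allow $h$ to reverse orientation.

A *pruning* of $F=F_\pm$ is the end of an isotopy from $F$ that is supported in an open invariant set and makes all points of that set wandering [dC1, dCH]. We use only one property of prunings: each of their finite invariant sets has the braid type of an invariant set of $F$. The *pruning family* $\mathcal P(F)$ is the $C^0$ closure of the set of prunings.

Pruning theory was built to describe Hénon maps. For example, Mendoza [M2] uses it to compute the dynamics forced by homoclinic orbits, and proposes the result as a model of a Hénon map. This programme rests on two conjectures.

**Pruning front conjecture** ([CGP], formalized in [dCH]; we follow the statement in [M1]). *Up to semiconjugacy, every Hénon map belongs to $\mathcal P(F)$.*

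**Braid type conjecture** ([dCH]; see also [dCHH, BŠ]). *Every periodic orbit of a Hénon map has the braid type of a periodic orbit of the horseshoe.*

The best previous results are positive ones. Ishii [I] proved a symbolic version of the first conjecture for Lozi maps. Mendoza [M1] proved it on the nonwandering set for two open sets of Hénon parameters, one of which meets $b=1$. Boroński and Štimac [BŠ] proved a symbolic version for the Wang–Young parameters. The second conjecture is recorded as open in [dCHH].

The semiconjugacy must be restricted in some way, since every map factors onto a point. The standard quotient in this theory collapses continua of zero entropy [dC2, dCP]. The following definition allows this. We extend all maps to $S^2=\mathbb R^2\cup\{\infty\}$.

**Definition.** Let $f$ be a plane homeomorphism, and let $F=F_\pm$ have the same orientation. We call $f$ a *pruned horseshoe* if there are $G\in\mathcal P(F)$, a homeomorphism $\bar f$ of a compact metric space $X$, and continuous surjections $\pi,\pi':S^2\to X$ with connected fibres, such that:

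- $\pi f=\bar f\pi$, $\ \pi'G=\bar f\pi'$ and $\pi(\infty)=\pi'(\infty)$;
- any two points in a fibre of $\pi$ lie in a continuum of zero Bowen entropy for both $f$ and $f^{-1}$.

**Theorem A.** *There is an open set $\mathcal U$ of parameters containing*
$$\{(a,1):\tfrac9{16}<a<\tfrac54\}\quad\text{and}\quad\{(a,-1):\tfrac58<a<\tfrac34\}$$
*for all $a$ that are transcendental or non-dyadic rational, such that for $(a,b)\in\mathcal U$:*

1. *For every large prime $N$, the map $H_{a,b}$ has a saddle orbit of period $N$ (if $b>0$) or $2N$ (if $b<0$) whose braid type does not occur in $F_\pm$. For $b>0$ this braid type is pseudo-Anosov.*
2. *$H_{a,b}$ is not a pruned horseshoe.*

**Theorem B.** *Let $f$ be a $C^\infty$ plane diffeomorphism with a saddle fixed point $O$ that has a homoclinic tangency. If $f$ preserves orientation, assume that the multipliers of $O$ are positive. Then $f$ is a $C^\infty$ limit of diffeomorphisms, each of which has a $C^1$ neighbourhood containing no pruned horseshoe.*

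*For every $b\ne0$ there is a value of $a$, on the boundary of the horseshoe locus, for which $H_{a,b}$ is such a limit.*

Theorem A gives no explicit distance from $|b|=1$, and the maps in Theorem B are not polynomial. So the conjectures remain open for strongly dissipative Hénon maps themselves. We make no claim about purely symbolic versions that forget the embedding in the plane.

The idea of Theorem A is simple. In the horseshoe, outer orbits turn about the central fixed point more slowly than inner ones. Near the 1:3 resonance, the Hénon map twists the other way. This reversal of twist is known [DMS, DGG]. We show that it is visible in the braid type of a single orbit and that it survives limits and quotients.

**Conventions.** If $f$ preserves orientation, put $g=f$ and $M=F_+$. Otherwise put $g=f^2$ and $M=F_-^2$. A finite $g$-invariant set has *horseshoe type* if it has the braid type of an $M$-invariant set.

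A *basic set* is a transitive, locally maximal, hyperbolic Cantor set. A periodic point of a basic set is *two-sided* if the set accumulates on it along all four local separatrices. All but finitely many periodic points of a basic set are two-sided [NP].

## 2. Two invariants

Let $g$ be an orientation-preserving plane homeomorphism, and choose an isotopy $g_t$ from the identity to $g$. For $x\ne y$, let $w(x,y)$ be the change in the argument of $g_t(x)-g_t(y)$, measured in full turns. For an orbit $Y$ of period $N>1$ and a fixed point $p$, define the integers
$$e=\sum_{x,y\in Y,\ x\neq y}w(x,y),\qquad \ell=\sum_{x\in Y}w(x,p).$$
In a braid diagram, $e$ is the signed number of crossings within $Y$, and $2\ell$ is the signed number of crossings between $Y$ and $p$. Put
$$\rho(Y,p)=\ell/N\in\mathbb R/\mathbb Z,\qquad \delta(Y,p)=e-(N-1)\ell .$$

Changing the isotopy adds a constant integer to $w$, which changes neither $\rho$ nor $\delta$. For the same reason, we may compute them from any isotopy of embeddings of a disc containing $Y\cup\{p\}$. Both are preserved by orientation-preserving conjugacies, and both change sign under reflection. In particular, $\delta\sin2\pi\rho$ is preserved by every conjugacy.

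A *truncation* of $g$ is a compactly supported homeomorphism that agrees with $g$ on a closed disc containing $Y$. By Alexander's trick, it gives $Y$ the same braid type. The next lemma is standard Nielsen theory.

**Lemma 1.**

(a) *If $Y$ lies in a closed disc $D$ with $g(D)\subset D$, and $p\notin D$, then $\rho(Y,p)=0$.*

(b) *Suppose $g_0,g_1$ are compactly supported and $(g_0,Y_0)\cong(g_1,Y_1)$ by an orientation-preserving homeomorphism. For each value $(\rho,\delta)$ with $\rho\ne0$, the fixed points having these invariants have the same total index for $g_0$ and for $g_1$.*

*Proof.* (a) The argument of $x-p$ has a continuous branch $\alpha$ on $D$. The function $w(x,p)-\alpha(gx)+\alpha(x)$ is a constant integer on $D$. Summing over $Y$ gives $N\mid\ell$.

(b) We may assume that $Y_0=Y_1=Y$ and that the maps are joined by an isotopy $g_s$, rel $Y$, of a large closed disc. The set $\{(s,p):g_sp=p\}$ is compact and avoids $[0,1]\times Y$. The function $(\rho,\delta)$ is locally constant on it. Homotopy invariance of the fixed point index gives the claim. ∎

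## 3. Constraints on horseshoe orbits

Label periodic points by their itineraries. Let $\Pi=\{\overline1\}$ if $M=F_+$, and $\Pi=\{\overline{01},\overline{10}\}$ if $M=F_-^2$. These fixed points of $M$ have negative multipliers, and hence index $+1$. Write $\|\rho\|$ for the distance from $\rho$ to $0$ in $\mathbb R/\mathbb Z$.

**Proposition 2.** *Let $Y$ be an orbit of $M$ of period $N>1$.*

(a) *$\rho(Y,p)=0$ for every fixed point $p\notin\Pi$.*

(b) *$\delta(Y,p)\sin2\pi\rho(Y,p)\le0$ for $p\in\Pi$.*

(c) *For each $\eta>0$ there is $\varepsilon>0$ such that, for large $N$, at most $e^{\eta N}$ orbits of period $N$ satisfy $\|\rho(Y,p)\|<\varepsilon$ for all $p\in\Pi$.*

*Proof.* Order the periodic points by their horizontal coordinate. On this coordinate $F_\pm$ acts as a full tent map $T$.

The map $F_+$ turns the right branch through half a turn over the left branch. So its braid has one positive crossing for each pair whose order is reversed by $T$, and no other crossings. Since $F_-^2=F_+\circ(RF_+R)$, a reversal under $F_-^2$ counts $-1$ at the first step and $+1$ at the second.

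Let $S=T$ or $S=T^2$ accordingly, and call its laps $L_1<L_2<L_3<L_4$. For $S=T$ the last two are empty. For $S=T^2$ the laps have codes $00,01,11,10$. Among the pairs $x<y$ reversed by $T^2$, the reversal occurs at the first step exactly when $y\in L_4$. In both cases we obtain the rule:

> A pair $x<y$ contributes $0$ if $Sx<Sy$. Otherwise it contributes $-1$ if $y\in L_4$, and $+1$ if $y\notin L_4$.

(a) The sink and $\overline0$ cross nothing. There remains $p=\overline1\in L_3$ for $S=T^2$. Points passing from the left of $p$ to its right cross it positively. Equally many points pass from right to left. These lie in $L_4$ and cross $p$ negatively. So $\ell=0$.

(b) The map $F_-$ commutes with $F_-^2$ and exchanges $\overline{01}$ and $\overline{10}$. It therefore suffices to treat the fixed point $p\in L_2$. Divide $Y$ into six consecutive sets:

| Set | Position of $x$ | Position of $Sx$ |
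|---|---|---|
| $A$ | $x<p$ | $Sx<p$ |
| $B$ | $x<p$ | $Sx>p$ |
| $C$ | $x>p,\ x\in L_2\cup L_3$ | $Sx<p$ |
| $D$ | $x\in L_3$ | $Sx>p$ |
| $D'$ | $x\in L_4$ | $Sx>p$ |
| $C'$ | $x\in L_4$ | $Sx<p$ |

We use the same letters for their cardinalities. Invariance of $Y$ gives $B=C+C'$. Hence $2\ell=B+C-C'=2C$, and
$$0\le \ell=C\le N/2. \tag{1}$$

The map $S$ is increasing on $A$ and on $D$. So positive crossings can occur only for pairs of types $AC$, $BB$, $BC$, $BD$ and $CC$. Every pair of type $DC'$ or $C'C'$ crosses negatively. Therefore
$$
\begin{aligned}
e&\le AC+\binom B2+BC+BD+\binom C2-DC'-\binom{C'}2\\
&=C\,(A+B+C+C'+D-1)\ \le\ \ell(N-1).
\end{aligned}
$$
Thus $\delta\le0$, while $\sin2\pi\rho\ge0$ by (1).

(c) For $F_+$, the set $C$ contains every point of $Y$ whose itinerary begins with $10$. By (1), the cyclic code of $Y$ changes symbol at most $2\varepsilon N$ times.

For $F_-^2$, the set $C$ consists of the points with $Tx>\overline{10}$. This inequality holds whenever the itinerary of $Tx$ begins with $100$ or $1011$. Using both points of $\Pi$, we find that these words occur at most $2\varepsilon N$ times in the cyclic code $(s_i)$ of length $2N$. In a cyclic word,
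$$\#001=\#100,\qquad \#110=\#011\le\#1011+\#100.$$
So $s_{i+2}\ne s_i$ for at most $8\varepsilon N$ indices $i$.

In either case there are at most $4\sum_{j\le8\varepsilon N}\binom{2N}{j}$ possible codes. This is at most $e^{\eta N}$ for small $\varepsilon$ and large $N$. ∎

Truncating $M$ outside the stadium, and applying Lemma 1 and Proposition 2(a), gives the following.

**Corollary 3.** *Suppose $Y$ is an orbit of period greater than one and $(g,Y)\cong(M,Y')$. Then there is a sign $\pm$ with the following property. For $\rho\ne0$, the total index of the fixed points of a truncation of $g$ with invariants $(\rho,\delta)$ equals the number of points of $\Pi$ with invariants $\pm(\rho,\delta)$ relative to $Y'$.*

## 4. Limits and quotients

**Proposition 4.** *Let the diffeomorphism $f$ be a pruned horseshoe, and let $\Lambda$ be a mixing basic set of $g$. Then every finite union $Z$ of two-sided periodic orbits of $\Lambda$ has horseshoe type.*

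We use two classical facts. A map is *monotone* if its fibres are connected.

- Let $X$ be a monotone image of $S^2$. Suppose a subset of $X$ has at least two points, and no point of $X$ separates any two of them. Then it lies in a unique true cyclic element $E$, and $E$ is a 2-sphere. Each component of $X\setminus E$ has a single boundary point. Collapsing each component to that point gives a monotone retraction $X\to E$ (Moore, Whyburn; see [W]).
- A monotone surjection $S^2\to S^2$ is a uniform limit of homeomorphisms [Y].

*Proof.* We may assume $|Z|\ge2$. Take $\pi,\pi',X,G$ from the definition, and let $\bar g$ be the map induced by $g$ on $X$.

*Step 1: the $\pi$-fibre of each $z\in Z$ is $\{z\}$.* Let $K\ni z$ be a nondegenerate continuum. On each of the four local separatrices, choose a nonempty relatively open piece $J_i$ of $\Lambda$ close to $z$. Through each point of $J_i$ take the local stable or unstable leaf transverse to that separatrix.

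By local product structure, we can arrange that any four such leaves, one from each family, bound a rectangle around $z$ of diameter less than that of $K$. Then $K$ meets the boundary of each such rectangle. Hence, for some $i$, it meets every leaf through $J_i$.

These leaves contract uniformly under one of $g^{\pm1}$. For that map, the entropy of $K$ is at least the entropy of $J_i$, which is $h_{\rm top}(g|_\Lambda)>0$. This proves the claim.

*Step 2: no fibre separates two points $z,z'\in Z$.* Suppose that a fibre $K$ does, and let $N$ be the period of $z$. By mixing, $W^s(z)$ accumulates on $z'$, so it meets $K$. The fibres $g^{Nj}K$ then contain points tending to $z$. By Step 1 and compactness, these fibres shrink to $z$. So one of them lies in the local stable manifold of $z$. This is impossible, because a subcontinuum of an arc does not separate the sphere.

*Step 3: reduction to a sphere.* By Step 2, $\pi(Z)$ lies in one true cyclic element $E$. By uniqueness, $\bar gE=E$, and the retraction onto $E$ commutes with $\bar g$.

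For $z\in Z$, the set $X\setminus\{\pi z\}=\pi(S^2\setminus\{z\})$ is connected. So the retraction sends no other point to $\pi z$. Composing $\pi$ and $\pi'$ with the retraction, we may assume that $X=S^2$, that both maps fix $\infty$, and that the conclusion of Step 1 still holds.

*Step 4: approximation.* Choose homeomorphisms $h_j\to\pi$ fixing $\infty$. Then $h_jgh_j^{-1}\to\bar g$ uniformly, because $h_jg$ and $\bar gh_j$ have the same limit. Apply the same argument to $\pi'$, and then approximate $G$ by prunings. We obtain homeomorphisms $g'_j\to\bar g$, fixing $\infty$, all of whose finite invariant sets in the plane have horseshoe type.

Let $z\in Z$ have period $N$. The fibre over a fixed point of $\bar g^N$ near $\pi z$ is a $g^N$-invariant set near the saddle $z$, so it equals $\{z\}$. Thus $\pi z$ is an isolated fixed point of $\bar g^N$.

Take a small disc $D$ around $\pi z$. For large $j$, the set $h_j^{-1}D$ is a small neighbourhood of $z$. So $h_jg^Nh_j^{-1}$ has index $\pm1$ in $D$, and therefore so does $\bar g^N$.

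It follows that, for large $j$, the map $g'_j$ has an invariant set $Z'_j$ of cardinality $|Z|$, with $Z'_j\to\pi(Z)$. Braid type is locally constant on pairs consisting of a homeomorphism and an invariant set of given cardinality. Hence, for large $j$,
$$(g,Z)\cong(h_jgh_j^{-1},h_jZ)\cong(\bar g,\pi Z)\cong(g'_j,Z'_j).\qquad∎$$

## 5. Proof of Theorem A

Fix one of the listed parameters with $b=\pm1$. Then $g$ preserves area, and orbits of $H_{a,b}$ correspond to solutions of
$$x_{j+1}+bx_{j-1}=a-x_j^2. \tag{2}$$

### 5.1. The sign of the twist

In each case we exhibit a fixed point $p$ of $g$ with multipliers $e^{\pm2\pi i\omega}$, where $\frac14<\omega<\frac13$. There is then no resonance of order at most four. In analytic area-preserving coordinates, possibly reversing orientation, the Birkhoff normal form is
$$z\mapsto z\,e^{2\pi i(\omega+\tau|z|^2)}+O(|z|^4).$$

We claim that $\tau>0$. The circles $|z|=\text{const}$ give solutions of (2), up to fourth-order errors, with frequency $\varphi=2\pi(\omega+\tau|z|^2)$. So it suffices to show that $\varphi$ increases at second order in the amplitude $\epsilon$. The values of $a$ at which the twist vanishes are known [DMS, DGG]; we include the computation to fix its sign.

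**The case $b=1$.** Put $c=1-\sqrt{1+a}\in(-\frac12,-\frac14)$. Then $p=(-c,-c)$ is fixed and $\cos2\pi\omega=c$. Substituting $x_j=-c+u(t+j\varphi)$ in (2) gives
$$u(t+\varphi)+u(t-\varphi)-2cu(t)=-u(t)^2.$$
Write $u=\epsilon\cos t+\epsilon^2(k_0+k_2\cos2t)+\cdots$. The second-order terms give
$$k_0=-\frac1{4(1-c)},\qquad k_2=\frac1{4(1-c)(1+2c)}.$$
The coefficient of $\cos t$ then gives, to second order,
$$2\cos\varphi=2c-\epsilon^2(2k_0+k_2)=2c+\epsilon^2\frac{1+4c}{4(1-c)(1+2c)}.$$
The last fraction is negative, so $\tau>0$.

**The case $b=-1$.** Put $\alpha=\sqrt a$. Then $p=(\alpha,-\alpha)$ has period two, and $\cos2\pi\omega=1-2a\in(-\frac12,-\frac14)$. Write
$$x_{2j}=\alpha+u(t+j\varphi),\qquad x_{2j+1}=-\alpha+v\bigl(t+(j+\tfrac12)\varphi\bigr),\qquad\zeta=u-iv.$$
Equation (2) becomes
$$\zeta(t+\tfrac\varphi2)-\zeta(t-\tfrac\varphi2)-2i\alpha\zeta=\tfrac{1+i}4(\zeta^2+\bar\zeta^2)-\tfrac{1-i}2|\zeta|^2.$$
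Write $\zeta=\epsilon e^{it}+\epsilon^2(k_0+k_2e^{2it}+k_{-2}e^{-2it})+\cdots$ and $s=\sin2\pi\omega$. Then
$$k_0=-\frac{1+i}{4\alpha},\qquad k_2=\frac{1-i}{8(s-\alpha)},\qquad k_{-2}=-\frac{1-i}{8(s+\alpha)}.$$
Since $s^2-\alpha^2=a(3-4a)$, the coefficient of $e^{it}$ gives
$$2i\left(\sin\tfrac\varphi2-\alpha\right)=\epsilon^2\left[\tfrac{1+i}2(k_0+\bar k_{-2})-\tfrac{1-i}2(\bar k_0+k_2)\right]=i\epsilon^2\frac{8a-5}{4\alpha(3-4a)}.$$
The last fraction is positive, so again $\tau>0$.

Now write $z=\sqrt I\,e^{2\pi i\theta}$. A lift $\tilde g(\theta,I)=(\theta',I')$ satisfies
$$\theta'=\theta+\omega+\tau I+O(I^{3/2}),\qquad \partial\theta'/\partial I=\tau+O(I^{1/2}).$$
By Moser's twist theorem [SM], invariant graphs over $\theta$, with distinct rotation numbers, accumulate on $p$. Choose one bounding a small invariant disc $\Delta$ such that, on $\Delta\setminus\{p\}$,
$$\partial\theta'/\partial I>0,\qquad \tfrac14<\theta'-\theta<\tfrac13.$$
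The only fixed point of $g$ in $\Delta$ is $p$, and it has index $1$. If $b=-1$, take $\Delta$ disjoint from $H_{a,b}\Delta$. We compute $\rho$ and $\delta$ with the orientation of the coordinate $z$.

### 5.2. Braids in the twist disc

The next lemma uses the classical fact that all crossings between orbits of a twist map have the same sign; compare [BH].

**Lemma 5.** *Every periodic orbit $Y\subset\Delta\setminus\{p\}$ has $\rho=\rho(Y,p)\in(\frac14,\frac13)$ and $\delta(Y,p)\ge0$. If $\delta=0$, then every lifted orbit $(\theta_j,I_j)$ in $Y$ satisfies*
$$|\theta_j-\theta_0-j\rho|<1\quad\text{for all }j. \tag{3}$$

*Proof.* The function $v=\theta'-\theta-\omega$ increases strictly along rays and vanishes at $p$. Use it as the radial coordinate. Then $g$ is reached by the isotopy
$$(\theta,v)\mapsto(\theta+t(\omega+v),\,v),\qquad 0\le t\le1,$$
followed by an isotopy of embeddings along rays. Thus $w(x,p)=\omega+v(x)$, and $\rho$ is the mean of this function on $Y$.

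Regard these polar coordinates as complex numbers, with $p=0$. For each unordered pair $\{x,y\}\subset Y$, follow $q=(x-y)^2/(xy)$ during the isotopy. Its argument changes by $2w(x,y)-w(x,p)-w(y,p)$. Since $g$ permutes the pairs, these paths join into closed loops of total winding number $\delta$.

The number $q$ is positive real exactly when $x$ and $y$ lie on the same ray. In the rotating stage the outer point, say $x$, turns faster. With $\xi=\log(x/y)>0$, we have $q=4\sinh^2(\xi/2)$ and $d\log q=\coth(\xi/2)\,d\xi$. So $q$ crosses the positive axis counterclockwise, possibly after resting on it during a radial stage.

Therefore $\delta\ge0$, and equality means that no two points are ever on the same ray. In that case $\tilde g$ preserves the $\theta$-order on the lift of $Y$. Its action there extends to a lift of a circle homeomorphism with rotation number $\rho$. This gives (3). ∎

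### 5.3. Two nondegeneracy facts

**Lemma 6.** *No periodic point of $H_{a,b}$ has a root of unity as a multiplier.*

*Proof.* There is a non-archimedean absolute value on $\mathbb C$ with $|2|=1$ and $|a|>1$. For rational $a$, extend the absolute value of an odd prime dividing the denominator. For transcendental $a$, extend the degree absolute value of $\mathbb Q(a)$.

For a periodic solution of (2), the number $m=\max|x_j|$ satisfies $m^2\le\max(|a|,m)$. So $m<|a|$, and (2) gives $|x_j|^2=|a|>1$ for every $j$. The linearized equation is $2x_jv_j=-v_{j+1}-bv_{j-1}$. A nonzero periodic solution would violate it at an index where $|v_j|$ is maximal. ∎

**Lemma 7** (Ushiki [U]). *An unstable manifold and a stable manifold of periodic saddles of $g$ cannot share an arc.*

*Proof.* Pass to an iterate fixing both saddles. The complexified manifolds are injective holomorphic immersions of $\mathbb C$ in $\mathbb C^2$. Glue the two copies of $\mathbb C$ wherever they parametrize the same germ of a curve. The result is Hausdorff by the identity theorem.

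If an arc is shared, we obtain a connected Riemann surface. It is noncompact, since it maps nonconstantly to $\mathbb C^2$. By uniformization, a connected noncompact Riemann surface containing $\mathbb C$ as an open subset equals that subset. So the two copies coincide. The iterate of $g$ then acts on them both as a linear expansion and as a linear contraction, which is impossible. ∎

### 5.4. A mixing basic set

**Proposition 8.** *The set $\Delta\setminus\{p\}$ contains a mixing basic set $\Lambda$ of $g$ which, for every large prime $N$, contains an orbit $Y$ of period $N$ with $\delta(Y,p)>0$.*

*Proof.* Take an annulus in $\Delta$ bounded by two invariant graphs with different rotation numbers. Choose $m/n$ in lowest terms strictly between these numbers. Let $h$ be the generating function, so that $I=-\partial_1h$, $I'=\partial_2h$ and $\partial_1\partial_2h<0$. We use the following facts from Aubry–Mather theory [B, MF, MM].

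- Minimizing periodic orbits of rotation number $m/n$ exist and have period $n$. Their lifts form a set that is totally ordered by $\theta$, and $\tilde g$ preserves this order.
- Adjacent points of this set are joined by minimizing heteroclinic orbits in both directions. All these orbits lie in the interior of the annulus.
- Minimizing orbits have no conjugate points. A nondegenerate minimizing periodic orbit is a saddle with positive multipliers.

By Lemma 6 and compactness, there are finitely many minimizing periodic orbits of rotation number $m/n$, and they are saddles. List their lifted points in order as $z_i$, $i\in\mathbb Z$. These are fixed points of $\Phi=\tilde g^n-(m,0)$.

*Step 1: $W^u(z_i)$ crosses $W^s(z_{i\pm1})$ with finite order of contact.* Let $(\theta_j,I_j)$ be a minimizing heteroclinic orbit. The eigendirections of the limiting saddles are not vertical, since there are no conjugate points.

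For large $k$, the local unstable manifold at time $-k$ is therefore a graph $I=U'(\theta)$, and the local stable manifold at time $k$ is a graph $I=-V'(\theta)$. Up to constants, $U$ and $V$ are the actions of the corresponding half-orbits, with the action of $(\theta_j)$ subtracted term by term. These sums converge exponentially. By minimality,
$$U(\xi_{-k})+\sum_{j=-k}^{k-1}h(\xi_j,\xi_{j+1})+V(\xi_k)$$
has a local minimum at $\xi_j=\theta_j$.

Its Hessian is positive semidefinite and tridiagonal, with nonzero off-diagonal entries. A null vector whose last entry is zero must vanish. So the submatrix omitting $\xi_k$ is positive definite.

Solve the critical point equations for the other variables. This leaves an analytic function $\hat U(\xi_k)+V(\xi_k)$ with a local minimum, where $I=\hat U'$ is the piece of unstable manifold at time $k$. By Lemma 7 this function is not constant. Hence $\hat U'+V'$ changes sign at a zero of finite order.

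*Step 2: there are transverse intersections.* Suppose that $W^u(z)$ crosses $W^s(z')$ and $W^u(z')$ crosses $W^s(z'')$, both with finite order of contact. In Moser's analytic normal form at $z'$ [Mo],
$$\Phi(u,v)=\bigl(\mu(s)u,\ v/\mu(s)\bigr),\qquad s=uv,\quad\mu(0)>1.$$
We may take the two crossing points on the positive half-axes of this chart.

Because the curves cross the axes, each has a half-branch in the quadrant $u,v>0$. These half-branches are given by convergent Puiseux series: $\log v=\beta(s)$ for $W^u(z)$, and $\log u=\gamma(s)$ for $W^s(z'')$. The image of the first under $\Phi^k$ meets the second where
$$\log s+k\log\mu(s)-\beta(s)-\gamma(s)=0.$$
For large $k$ there is a solution $s\asymp\mu(0)^{-k}$. There the derivative of the left side is $s^{-1}(1+o(1))\neq0$. So $W^u(z)$ meets $W^s(z'')$ transversally.

Apply this first to the triple $(z_i,z_{i+1},z_i)$, and then to $(z_i,z_i,z_{i\pm1})$. We obtain transverse heteroclinic orbits from $z_i$ to $z_{i\pm1}$.

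*Step 3: the basic set.* In the annulus, finitely many of these heteroclinic orbits represent all the connections. By the Smale–Birkhoff theorem they lie, together with the saddles, in a basic set $\Lambda$. The set $\Lambda$ is mixing, because the projection of $z_0$ and its $g$-image are homoclinically related in $\Lambda$ as fixed points of $g^n$.

Shadowing a long chain $z_0\to z_1\to\cdots$ gives an orbit segment in $\Lambda$ with $\theta_j-\theta_0>jm/n+2$. A chain $z_0\to z_{-1}\to\cdots$ gives one with $\theta_{j'}-\theta_0<j'm/n-2$.

By specification, for each large prime $N$ there is an orbit $Y\subset\Lambda$ of period $N$ that closely shadows both segments. For this orbit, (3) would imply both $\rho>m/n$ and $\rho<m/n$. So Lemma 5 gives $\delta>0$. ∎

### 5.5. Conclusion

Let $Y$ be as in Proposition 8, and truncate $g$ outside $\Delta$. By Lemma 1(a), $p$ is the only fixed point with $\rho\ne0$. It has index $1$ and satisfies $\delta\sin2\pi\rho>0$. By Corollary 3 and Proposition 2(b), $Y$ does not have horseshoe type.

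If $b=-1$, the orbit $Y\cup H_{a,b}Y$ has period $2N$. It cannot have the braid type of an orbit of $F_-$, since squaring would give $Y$ horseshoe type.

If $b=1$, the braid type of $Y$ is irreducible because $N$ is prime. It is not of finite order, by Lemma 1(b), because the centre of a rigid rotation has $\delta=0$. So it is pseudo-Anosov.

For all nearby parameters, $\Lambda$ continues as a mixing basic set. Its periodic orbits move continuously and so keep their braid types. Let $\mathcal U$ be the union of these neighbourhoods. This proves part 1.

For large $N$ the continued orbit is two-sided. Proposition 4 then gives part 2. ∎

## 6. Proof of Theorem B

We construct horseshoes whose entropy is bounded below while their invariants $\rho$ tend to zero, contradicting Proposition 2(c). Fix $r\geq1$.

*Step 1: an arc of tangency.* Gonchenko, Turaev and Shilnikov proved the following ([GTS]; see also [MT, Theorem 1]). If a saddle has a homoclinic tangency, then an arbitrarily $C^\infty$-small perturbation gives that saddle homoclinic tangencies of every order.

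A tangency of order greater than $r$ can be flattened by a $C^r$-small perturbation. So we may assume that $W^u(O)$ and $W^s(O)$ share an arc.

*Step 2: horseshoes near the tangency.* We use Newhouse's construction [N, DN]. Choose coordinates in which the local stable and unstable manifolds of $O$ are the $x$- and $y$-axes. Let $J\subset W^u(O)$ be a short arc of the $x$-axis. Let $\chi$ be a bump function equal to $1$ near a subarc $J_0$, with small support missing $O$ and the other iterates of $J$. For large $\nu$, put
$$A=\nu^{-r-1},\qquad \phi_\nu(x,y)=\bigl(x,\ y+A\chi(x,y)\sin\nu x\bigr),\qquad f_\nu=\phi_\nu\circ f.$$
Then $f_\nu\to f$ in $C^r$. For $f_\nu$, the arc $J_0$ lies in $W^s(O)$, and the graph $y=A\sin\nu x$ over $J_0$ lies in $W^u(O)$.

Let $Q=J_0\times[-A/2,A/2]$, and take an even integer $k\sim K\log\nu$. A passage near $O$ lasting $k-O(1)$ steps expands and contracts by factors of at least $\nu^{cK}$, where $c>0$ depends only on $O$. Fix $K$ so large that $\nu^{cK}\gg A^{-2}$.

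Then $f_\nu^k(Q)$ contains a band of width $o(A)$ along the sine curve. This band crosses $Q$ from bottom to top $\asymp\nu$ times, with slope at least $A\nu/2$ in absolute value. The preimages of the crossing strips run across $Q$ from left to right. The cone conditions hold because $A\nu\gg\nu^{-cK}$.

We obtain a hyperbolic full shift on $\asymp\nu$ symbols for $f_\nu^k$. Let $\Gamma$ be its $f_\nu$-orbit, and let $g_\nu$ be $f_\nu$ or $f_\nu^2$, as in our conventions. The set $\Gamma$ has three properties.

1. $h_{\rm top}(g_\nu|_\Gamma)\ge\eta:=1/(2K)$ for all large $\nu$.
2. For each neighbourhood $V$ of $O$, each circuit of $k$ iterates lies in $V$ apart from initial and final segments whose lengths are bounded independently of $\nu$.
3. $\Gamma$ lies in a mixing basic set $\Lambda$ of $g_\nu$.

For the third property, note that the stable leaves in $Q$ cross the sine curve transversally, and the unstable leaves cross $J_0$ transversally. So $\Gamma$ is homoclinically related to $O$. A basic set containing a fixed point is mixing.

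*Step 3: the invariants $\rho$ are small.* Choose $\varepsilon$ from Proposition 2(c) for $\eta/2$. Truncate all the $g_\nu$ in the same smooth way outside a large disc. The resulting maps converge in $C^1$. So their winding functions $w_\nu$ may be chosen to be uniformly bounded and uniformly convergent.

We claim that, for large $\nu$,
$$\|\rho(Y,p)\|<\varepsilon \tag{4}$$
for every periodic orbit $Y\subset\Gamma$ and every fixed point $p$ of the truncation.

Fixed points $p\ne O$ stay a definite distance from $O$, and $w_\nu(O,p)$ is an integer. If $V$ is small, then $|w_\nu(x,p)-w_\nu(O,p)|<\varepsilon/2$ for $x\in V$, uniformly in $\nu$ and $p$. Property 2 gives $\|\rho(Y,p)\|\le\varepsilon/2+O(1/k)$.

Now take $p=O$. The multipliers of $g_\nu$ at $O$ are positive, so each passage through $V$ stays in one local quadrant. The sum of $w_\nu(\cdot,O)$ over a passage of length $j$ is therefore $jw_0+O(1)$, for a fixed integer $w_0$. Thus $\|\rho(Y,O)\|=O(1/k)$. This proves (4).

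*Step 4: counting.* Fix a large $\nu$. By property 1, there are arbitrarily large $N$ for which $\Gamma$ contains more than $e^{\eta N/2}$ orbits of period $N$, all two-sided in $\Lambda$. Let $Z$ be their union.

If $Z$ had horseshoe type, these orbits would correspond to distinct orbits $Y'$ of $M$ of period $N$. By (4) and Corollary 3, each would satisfy $\|\rho(Y',p)\|<\varepsilon$ for all $p\in\Pi$. This contradicts Proposition 2(c).

By Proposition 4, $f_\nu$ is not a pruned horseshoe. The set $\Lambda$, its two-sided orbits and the braid type of $Z$ persist under $C^1$ perturbation. So no nearby diffeomorphism is a pruned horseshoe either. Since $r$ was arbitrary, the first assertion follows.

*Step 5: the Hénon family.* Fix $b\ne0$, and decrease $a$ from $+\infty$ to the first value at which $H_{a,b}$ is not a hyperbolic horseshoe. This map has entropy $\log2$. By Bedford and Smillie [BS, Theorems 2 and 3], it has a quadratic tangency between invariant manifolds of its fixed points.

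If $b>0$, this is a homoclinic tangency of the fixed point with positive multipliers, and the first assertion applies.

If $b<0$, the tangency is between the two fixed points. These are homoclinically related: any two saddles have transverse heteroclinic points in $\mathbb C^2$, and at entropy $\log 2$ all bounded orbits are real [BLS]. By the inclination lemma, an arbitrarily $C^\infty$-small perturbation creates a homoclinic tangency of one of them. The first assertion applies to that perturbation. ∎
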